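\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand*{\dif}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title[Global regularity for the Boltzmann-Fermi-Dirac equation]{Velocity averaging and global regularity for the Boltzmann-Fermi-Dirac equation with soft potentials and large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spatially inhomogeneous Boltzmann equation for fermions is globally well-posed in $\R^3$ for large data, and that it propagates smoothness, for every collision kernel bounded by a multiple of $|v-v_*|^\gamma$ with $-3<\gamma\le-\frac13$. The upper endpoint is energy-critical. Uniqueness for general large data was previously known for integrable kernels, a class which contains no power law. The proof combines velocity averaging with De Giorgi's method, applied to the levels of the speed $|v|$. It also yields scattering for large data, a continuation criterion for the classical equation, and global well-posedness for the two-dimensional Fermi gas with contact interaction.
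\end{abstract}
\maketitle

\section{Introduction}
We study the Cauchy problem for the Boltzmann-Fermi-Dirac equation
\begin{equation}\label{BFD}
(\partial_t+v\cdot\nabla_x)f=Q(f),\qquad f|_{t=0}=f_0,
\end{equation}
for a function $f(t,x,v)\in[0,1]$ on $[0,\infty)\times\R^3\times\R^3$. The collision operator is
\begin{equation}\label{Q}
Q(f):=\int_{\R^3}\int_{\mathbb{S}^2}B\,\big[f'f'_*(1-f)(1-f_*)-ff_*(1-f')(1-f'_*)\big]\dif\sigma\dif v_*,
\end{equation}
where $f_*,f',f'_*$ are the values of $f(t,x,\cdot)$ at $v_*$ and at
\[
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad v'_*=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\sigma .
\]
The kernel $B$ is a measurable function of $|v-v_*|$ and $(v-v_*)\cdot\sigma$. Our only assumption on it is
\begin{equation}\label{H}
0\le B\le\Lambda|v-v_*|^\gamma\qquad\text{for some }\Lambda>0\text{ and }-3<\gamma\le-\tfrac13 .
\end{equation}

\subsection{Main results}
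We first fix the notion of solution. A measurable function $f$ with values in $[0,1]$ is a \emph{mild solution} of \eqref{BFD} if, for almost every $(x,v)$, the gain and loss parts of $Q(f)(s,x+sv,v)$ are locally integrable in $s\ge0$ and
\[
f(t,x+tv,v)=f_0(x,v)+\int_0^tQ(f)(s,x+sv,v)\dif s\quad\text{for all }t.
\]
We write $\|g\|_k:=\sup\langle v\rangle^k|g|$, where $\langle v\rangle:=(1+|v|^2)^{1/2}$, and we introduce the operators
\[
G(g,h)(v):=\int_{\R^3}\int_{\mathbb{S}^2}|v-v_*|^\gamma g'h'_*\dif\sigma\dif v_*,\qquad
L(h)(v):=4\pi\int_{\R^3}|v-v_*|^\gamma h_*\dif v_* .
\]

The main estimate uses the equation only through two inequalities. Given $k\ge4$ and $T,\Lambda,E>0$, let $\mathcal S(T,\Lambda,E)$ be the class of measurable functions $f:[0,T]\times\R^6\to[0,1]$ that are absolutely continuous along almost every characteristic $t\mapsto(t,x+tv,v)$, have $\sup_{t\le T}\|f(t)\|_k<\infty$, and satisfy
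\begin{equation}\label{class}
-\Lambda fL(f)\le(\partial_t+v\cdot\nabla_x)f\le\Lambda G(f,f),\qquad
\sup_{t\le T}\iint|v|^2f(t,x,v)\dif x\dif v\le E .
\end{equation}

\begin{theorem}[boundedness of velocity averages]\label{bdd}
Let $-3<\gamma\le-\frac13$, $k\ge4$ and $f\in\mathcal S(T,\Lambda,E)$. Then, for all $t\in[0,T]$ and $R\ge1$,
\[
\sup_x\int_{|v|\ge R}f(t,x,v)\dif v\le C\big(1+\|f(0)\|_k\big)R^{3-k}.
\]
If $\gamma>-1$, the constant $C$ depends only on $\gamma,k,\Lambda,E$. If $\gamma\le-1$, it also depends on an upper bound for $T$.
\end{theorem}

\begin{theorem}[global regularity]\label{global}
Assume \eqref{H}. Let $k\ge4$ and suppose that
\begin{equation}\label{data}
0\le f_0\le1,\qquad \|f_0\|_k<\infty,\qquad \iint(1+|v|^2)f_0\dif x\dif v<\infty .
\end{equation}
\begin{enumerate}
\item[(i)] There is a global mild solution $f$ of \eqref{BFD} such that $\sup_{t\le T}\|f(t)\|_k<\infty$ for every $T>0$. It conserves mass, momentum and energy.
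\item[(ii)] Every mild solution $g$ with the same initial datum and with $\iint g(t)\le\iint f_0$ for all $t$ coincides with $f$.
\item[(iii)] If $f_0$ is a Schwartz function, then $f\in C^\infty([0,\infty)\times\R^6)$. All derivatives of $f$ decay faster than any power of $|v|$, uniformly in $x$ and locally uniformly in $t$.
\end{enumerate}
\end{theorem}

No smallness or symmetry is assumed. The datum may contain vacuum regions $\{f_0=0\}$ and saturated regions $\{f_0=1\}$. Three further results are proved in Section~\ref{sectionglobal}.
\begin{itemize}
\item For $-1<\gamma\le-\frac13$, solutions with a finite second moment in $x$ scatter (Corollary~\ref{scatter}).
\item Under \eqref{H}, solutions of the classical and bosonic equations can be continued as long as the unweighted norm $\|f(t)\|_{L^\infty}$ stays bounded (Corollary~\ref{classical}).
\item In dimension two, Theorem~\ref{global} holds for all bounded kernels (Theorem~\ref{twoD}).
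\end{itemize}

\subsection{Related work and contributions}
Dolbeault \cite{Do} proved global existence and uniqueness for \eqref{BFD} when $B\in L^1(\R^3\times\mathbb{S}^2)$. In that case the bound $f\le1$ alone makes the collision frequency bounded. A power-law tail is integrable only if $\gamma<-3$, and no nonzero homogeneous kernel is integrable. For non-integrable kernels, global weak solutions were constructed by compactness by Lions \cite{Li3} and, for very soft potentials, by Lu \cite{Lu}. These constructions give neither uniqueness nor smoothness. Unique global solutions are available near equilibrium or vacuum, see \cite{OW}, and for soft potentials under a smallness condition on the defects of mass, energy and entropy \cite{ZLi}.

To our knowledge, uniqueness and regularity for general large data were open for every power-law kernel. Theorem~\ref{global} settles this question for $-3<\gamma\le-\frac13$ with angular cutoff. It does not cover $\gamma>-\frac13$ in dimension three, in particular hard spheres, where the energy is supercritical. Periodic boxes and kernels without cutoff are not treated either.

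For the Landau-Fermi-Dirac equation, whose collision operator is a diffusion, global smooth solutions were recently obtained by Golding and Henderson \cite{GH}. For the classical Boltzmann equation, large data give the renormalized solutions of DiPerna and Lions \cite{DPL}. Strong solutions for large data are known in one space dimension: see \cite{BCP,Wy} for truncated kernels and the recent work \cite{Zhu26} for hard spheres. A concentration criterion for large solutions is studied in \cite{HJKLP}, and blow-up for very hard potentials in \cite{JSWZZ}.

Our strategy has a parallel in the work of Zhu \cite{Zhu} on kinetic Fokker-Planck equations with rough coefficients, which develops the method of Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. There, the collision term improves a subsolution in $v$ only, and velocity averaging passes the improvement on to $x$. De Giorgi's first lemma then turns smallness into boundedness, and an intermediate value lemma shows that smallness is reached after finitely many levels. Our presentation follows this scheme, but each ingredient is different, as explained in \S\ref{method}.

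\subsection{Motivation and background}
\subsubsection{Physical interpretation}
Equation \eqref{BFD} goes back to Nordheim \cite{No} and to Uehling and Uhlenbeck \cite{UU}. The factors $1-f$ express the exclusion principle: a particle cannot be scattered into an occupied state. A repulsive potential $|x|^{-s}$ gives the exponent $\gamma=1-\frac4s$; see \cite{Vi}. With Grad's angular cutoff, \eqref{H} thus corresponds to $1<s\le3$.

Since $f\le1$, the density $\rho:=\int f\dif v$ can only become large if high speeds become populated. The singularity to be excluded is therefore an implosion, in which a small region of gas becomes both dense and hot.

\subsubsection{Scaling}
For $\lambda>0$, the transformation
\begin{equation}\label{scaling}
f\longmapsto f\big(\lambda^{-3-\gamma}t,\lambda^{-2-\gamma}x,\lambda v\big)
\end{equation}
preserves the bound $0\le f\le1$ and the differential inequalities in \eqref{class}. It multiplies the energy by $\lambda^{1+3\gamma}$. When we zoom in on high speeds, that is, as $\lambda\to\infty$, the energy becomes small if $\gamma<-\frac13$ and is unchanged if $\gamma=-\frac13$. We call these cases subcritical and critical.

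\subsubsection{Velocity averaging and De Giorgi's method}\label{method}
The role of the diffusion is played by the gain term, which maps $L^q_v$ into $L^\infty_v$ with a rough coefficient controlled by the energy. Convolution-type bounds for the gain term are classical; see \cite{Ca,ACG}. Velocity averaging is used in physical space, through the change of variables $v\mapsto x-sv$ of \cite{BD,CP}. Combining it with an $L^\infty$ bound and the energy is an idea familiar from the Vlasov-Poisson system \cite{LP}.

As $f$ is already bounded, we work with the dyadic levels of $|v|$ instead of the levels of $f$. Levels of the kinetic variable also underlie De Giorgi's method for scalar conservation laws \cite{Si}. In the critical case, our intermediate value lemma says that a concentration at some speed leaves a fixed amount of energy at that speed forever. The energy is finite, so a cascade towards infinite speed must stop. The counting of concentration bubbles is reminiscent of Bourgain's argument for the energy-critical Schr\"odinger equation \cite{Bo}.

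\subsection{Notation}
We fix an exponent $q=q(\gamma)$ such that
\begin{equation}\label{q}
\frac{6}{3+\gamma}<q<\frac{8}{3+\gamma},\qquad\text{and}\quad q<3\ \text{ if }\gamma>-1 .
\end{equation}
Then $q>2$ and $\frac3q>1+\gamma$. Moreover, $q>3$ if $\gamma\le-1$. The conjugate exponent is $q'\in(1,2)$.

A constant is \emph{universal} if it depends only on $\gamma,k,\Lambda,E$, and $X\lesssim Y$ means $X\le CY$ with $C$ universal. For $r\in2^{\mathbb Z}$ we set $A_r:=\{v:r\le|v|<2r\}$, and sums over $r$ run over $2^{\mathbb Z}$. The ball of center $x$ and radius $\ell$ is $B_\ell(x)$. Suprema in $x$ and $v$ are essential suprema.

We will use two elementary inequalities, both obtained by splitting an integral at a radius and optimizing. For $h\ge0$, $v\in\R^3$ and $0\le\mu<3$,
\begin{equation}\label{bath}
\int\frac{h(u)}{|u-v|^{\mu}}\dif u\le C_\mu\|h\|_{L^\infty}^{\mu/3}\|h\|_{L^1}^{1-\mu/3},\qquad
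\|h\|_{L^1}^{5/3}\le C\|h\|_{L^\infty}^{2/3}\int|u-v|^2h(u)\dif u .
\end{equation}

\subsection{Organization of the paper}
Section~\ref{sectionva} contains the collision estimates and the averaging lemma. Theorem~\ref{bdd} is proved in Section~\ref{sectionbdd} in the subcritical case and in Section~\ref{sectioncrit} in the critical case. Section~\ref{sectionglobal} gives the proof of Theorem~\ref{global} and the further results. Local existence is proved in the appendix.

\section{Velocity averaging}\label{sectionva}
We first estimate the gain term at a fixed point $(t,x)$, and then average the result along characteristics.

\subsection{Gain of integrability in velocity}
Let $\m$ be the measure $\delta(a\cdot b)\dif a\dif b$ on $\R^3\times\R^3$, that is,
\[
\dif\m(a,b)=|a|^{-1}\dif S_{a^\perp}(b)\dif a=|b|^{-1}\dif S_{b^\perp}(a)\dif b,
\]
where $\dif S_{a^\perp}$ is the area measure on the plane $a^\perp$. Carleman's representation \cite{Ca,Vi}, in which $v'=v+a$ and $v'_*=v+b$, reads
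\begin{equation}\label{carleman}
G(g,h)(v)=4\int\big(|a|^2+|b|^2\big)^{\frac{\gamma-1}{2}}g(v+a)h(v+b)\dif\m(a,b).
\end{equation}
In particular, $G$ is symmetric. Since $|v'|^2+|v'_*|^2\ge|v|^2$, for $g,h\ge0$ we have
\begin{equation}\label{fast}
G(g,h)(v)\le G\big(g\one_{|\cdot|\ge|v|/2},h\big)(v)+G\big(h\one_{|\cdot|\ge|v|/2},g\big)(v).
\end{equation}

\begin{lemma}\label{gain}
Let $r,R\in2^{\mathbb Z}$ and $M:=\max\{r,R\}$. Let $g\ge0$ and $0\le h\le\one_{A_r}$, and set $\theta:=r^{-3}\int h$. Then, for $v\in A_R$,
\[
G(g,h)(v)\lesssim r^{3-\frac1q}M^{\gamma-\frac2q}\,\theta^{\frac1q}\,\|g\|_{L^q}.
\]
\end{lemma}

\begin{proof}
Set $\alpha:=8-q(3+\gamma)$, which lies in $(0,2)$ by \eqref{q}. H\"older's inequality for the measure $h(v+b)\dif\m$ gives $G(g,h)(v)\le4I_1^{1/q}I_2^{1/q'}$, where
\begin{align*}
I_1&:=\int g(v+a)^q\,|a||b|^{-\alpha}\,h(v+b)\dif\m,\\
I_2&:=\int\big(|a|^2+|b|^2\big)^{\frac{(\gamma-1)q'}{2}}\big(|a||b|^{-\alpha}\big)^{1-q'}h(v+b)\dif\m .
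\end{align*}
We say that $r$ and $R$ are \emph{separated} if $r\le R/4$ or $r\ge4R$. In that case $|b|\ge M/2$ whenever $v+b\in A_r$. Otherwise $M\le2r$, and $|b|\le4M$ whenever $v+b\in A_r$.

\medskip\noindent\textbf{Step 1.} The estimate of $I_1$.\\
A plane section of $A_r$ has area at most $4\pi r^2$. Using this in the separated case, and $\alpha<2$ in the other case, we obtain
\[
\int_{a^\perp}|b|^{-\alpha}h(v+b)\dif S(b)\lesssim r^2M^{-\alpha}.
\]
Hence $I_1\lesssim r^2M^{-\alpha}\|g\|_{L^q}^q$.

\medskip\noindent\textbf{Step 2.} The estimate of $I_2$.\\
Polar coordinates in the plane $b^\perp$ give
\[
I_2=2\pi\int h(v+b)\,|b|^{\alpha(q'-1)-1}\int_0^\infty\big(s^2+|b|^2\big)^{\frac{(\gamma-1)q'}{2}}s^{2-q'}\dif s\dif b .
\]
The inner integral converges, because $q'<2$ and because $\frac3q>1+\gamma$ is equivalent to $(2-\gamma)q'>3$. It equals a constant times $|b|^{(\gamma-2)q'+3}$. The total power of $|b|$ is
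\[
\alpha(q'-1)+(\gamma-2)q'+2=q'\Big(\frac{\alpha-2}{q}+\gamma\Big)=3q'-6=:-\mu .
\]
Here $\mu\in(0,3)$ and $1-\frac\mu3=q'-1\in(0,1)$. We claim that
\[
I_2\lesssim\int h(u)|u-v|^{-\mu}\dif u\lesssim r^3M^{-\mu}\theta^{q'-1}.
\]
In the separated case, this follows from $|u-v|\ge M/2$ and $\theta\le|A_1|$. In the other case it follows from \eqref{bath}. Since $\frac2q+\frac3{q'}=3-\frac1q$ and $-\frac\alpha q-\frac\mu{q'}=\gamma-\frac2q$, the two steps prove the lemma.
\end{proof}

The next estimate will convert bounds on averages into pointwise bounds. For a function $h$ of $v$, set
\[
[h]:=\|h\|_{L^\infty}+\sup_{s\ge0}\,(1+s)\int_{|u|\ge s}|h(u)|\dif u .
\]

\begin{lemma}\label{tame}
For $k\ge4$, with constants depending only on $\gamma$ and $k$,
\[
[h]\le C\|h\|_4,\qquad\|L(h)\|_{L^\infty}\le C[h],\qquad\|G(g,h)\|_k\le C\big(\|g\|_k[h]+[g]\|h\|_k\big).
\]
\end{lemma}

\begin{proof}
The first bound is immediate, and the second follows from \eqref{bath}. For the third, we may assume $g,h\ge0$, and it is enough to treat the first term in \eqref{fast}.

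Let $\beta:=\frac{3+\gamma}{4}\in(0,\frac23]$, so that $(|a|^2+|b|^2)^{\frac{\gamma-1}2}\le|a|^{\beta-2}|b|^{3\beta-2}$. If $|v+a|\ge|v|/2$, then $\langle v\rangle+|a|\le5\langle v+a\rangle$. Integrating first over $a\in b^\perp$ in \eqref{carleman}, we get
\[
G\big(g\one_{|\cdot|\ge|v|/2},h\big)(v)\le C\|g\|_k\langle v\rangle^{\beta-k}\int h(u)|u-v|^{3\beta-3}\dif u .
\]
It remains to bound the last integral by $C[h]\langle v\rangle^{-\beta}$. For $|v|\le1$ this is \eqref{bath}. For $|v|>1$, the region $|u|\ge|v|/2$ contributes at most $C[h]|v|^{-\beta}$ by \eqref{bath}. The region $|u|<|v|/2$ contributes at most $C[h]|v|^{3\beta-3}$, and $3\beta-3\le-\beta$.
\end{proof}

\subsection{Transfer to the space variable}
From here to the end of Section~\ref{sectioncrit}, we fix $f\in\mathcal S(T,\Lambda,E)$ and set $N:=1+\|f(0)\|_k$. For $r\in2^{\mathbb Z}$, $\ell>0$ and $\tau\in[0,T]$, define
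\begin{gather*}
\theta_r(t,x):=r^{-3}\int_{A_r}f\dif v,\qquad
U_r(\tau):=\sup_{t\le\tau}\sup_x\Big(r^{-3}\int_{A_r}f^q\dif v\Big)^{\frac1q},\\
\Theta_r(\ell,\tau):=\sup_{t\le\tau}\sup_x\ \ell^{-3}\int_{B_\ell(x)}\theta_r(t,y)\dif y .
\end{gather*}
Up to a constant, $\theta_r$ is the occupied fraction of the shell $A_r$. The energy bound gives $\int\theta_r(t,y)\dif y\le Er^{-5}$. Together with $f\le1$ and H\"older's inequality, this yields
\begin{equation}\label{trivial}
U_r(\tau)\le c_0:=|A_1|^{\frac1q},\qquad\Theta_r(\ell,\tau)\lesssim\min\big\{1,\ U_r(\tau),\ r^{-5}\ell^{-3}\big\}.
\end{equation}

\begin{lemma}[averaging lemma]\label{VA}
For $R\in2^{\mathbb Z}$ and $\tau\in[0,T]$,
\begin{equation}\label{recursion}
U_R(\tau)\le c_0NR^{-k}+C\kappa_R(\tau)\sum_{j\ge-1}2^{\frac{3j}{q}}U_{2^jR}(\tau),
\end{equation}
where $C$ is universal and
\[
\kappa_R(\tau):=\sum_r r^{3-\frac1q}\max\{r,R\}^{\gamma-\frac2q}R^{\frac3q}\int_0^\tau\Theta_r(2Rs,\tau)^{\frac1q}\dif s .
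\]
\end{lemma}

\begin{proof}
For $t\le\tau$ and almost every $x$, we have
\[
\|f(t,x,\cdot)\|_{L^q(|v|\ge R/2)}\le W:=R^{\frac3q}\sum_{j\ge-1}2^{\frac{3j}q}U_{2^jR}(\tau).
\]
By \eqref{fast}, $G(f,f)\le2\sum_rG(f\one_{|\cdot|\ge R/2},f\one_{A_r})$ on $A_R$. We integrate the upper inequality in \eqref{class} along characteristics and apply Lemma~\ref{gain}. For $t\le\tau$ and almost every $(x,v)\in\R^3\times A_R$, this gives
\begin{equation}\label{duhamel}
f(t,x,v)\le NR^{-k}+CW\sum_r r^{3-\frac1q}\max\{r,R\}^{\gamma-\frac2q}\int_0^t\theta_r(t-s,x-sv)^{\frac1q}\dif s .
\end{equation}
The change of variables $y=x-sv$ turns an average in velocity into an average in space:
\[
R^{-3}\int_{A_R}\theta_r(t-s,x-sv)\dif v\le(Rs)^{-3}\int_{B_{2Rs}(x)}\theta_r(t-s,y)\dif y\le8\,\Theta_r(2Rs,\tau).
\]
Taking the norm of \eqref{duhamel} in $L^q(A_R,R^{-3}\dif v)$ and using Minkowski's inequality, we obtain \eqref{recursion}.
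\end{proof}

We now estimate the coefficient $\kappa_R$ by means of the energy. When $\gamma>-1$, we set
\[
J_r(\tau):=\int_0^\infty\Theta_r\big(\lambda r^{-\frac53},\tau\big)^{\frac1q}\dif\lambda,\qquad\eta:=\frac3q-1\in\Big(0,\frac12\Big).
\]

\begin{lemma}\label{kappa}
If $\gamma\le-1$, then $\kappa_R(\tau)\lesssim T^{1-\frac3q}R^{3+\gamma-\frac8q}$. If $\gamma>-1$, then
\begin{equation}\label{kappaJ}
\kappa_R(\tau)\lesssim R^{\gamma+\frac13}\sum_r\min\Big\{\frac rR,\frac Rr\Big\}^{\eta}J_r(\tau)\qquad\text{and}\qquad J_r(\tau)\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma\le-1$, so that $q>3$. The last bound in \eqref{trivial} gives
\[
\kappa_R(\tau)\lesssim T^{1-\frac3q}\sum_r r^{3-\frac6q}\max\{r,R\}^{\gamma-\frac2q}.
\]
Since $3-\frac6q>0>3+\gamma-\frac8q$, the sum is comparable to its term $r=R$.

Let $\gamma>-1$, so that $q<3$. By \eqref{trivial}, $J_r(\tau)\lesssim\int_0^\infty\min\{1,\lambda^{-3/q}\}\dif\lambda\lesssim1$. The substitution $2Rs=\lambda r^{-5/3}$ yields
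\[
\kappa_R(\tau)\le\sum_r r^{\frac43-\frac1q}\max\{r,R\}^{\gamma-\frac2q}R^{\frac3q-1}J_r(\tau).
\]
The coefficient of $J_r$ equals $R^{\gamma+\frac13}(r/R)^{\frac43-\frac1q}$ for $r\le R$, and $R^{\gamma+\frac13}(R/r)^{\frac3q-\frac43-\gamma}$ for $r\ge R$. Both exponents of the ratio are at least $\eta$.
\end{proof}

\section{Boundedness in the subcritical case}\label{sectionbdd}
The following statement plays the part of De Giorgi's first lemma. It holds in the whole range of $\gamma$.

\begin{lemma}\label{first}
There is a universal $\kappa_0>0$ with the following property. If $R_0\in2^{\mathbb Z}$ satisfies $R_0^k\ge N$, and $\kappa_R(\tau)\le\kappa_0$ for all $R>R_0$, then
\[
U_R(\tau)\le2c_0(R_0/R)^k\quad\text{for all }R\in2^{\mathbb Z}.
\]
\end{lemma}

\begin{proof}
The quantity $Z:=\sup_R(R/R_0)^kU_R(\tau)$ is finite, since $\sup_t\|f(t)\|_k<\infty$. For $R\le R_0$, we have $(R/R_0)^kU_R(\tau)\le c_0$ by \eqref{trivial}. For $R>R_0$, Lemma~\ref{VA} gives
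\[
(R/R_0)^kU_R(\tau)\le c_0+C\kappa_0Z\sum_{j\ge-1}2^{(\frac3q-k)j}.
\]
The series converges. We choose $\kappa_0$ so that the last term is at most $Z/2$, and conclude that $Z\le2c_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bdd} for $\gamma<-\frac13$]
By Lemma~\ref{kappa} and \eqref{q}, $\kappa_R(T)$ is bounded by a constant times a negative power of $R$. The constant is universal if $\gamma>-1$, and is a universal multiple of $T^{1-3/q}$ otherwise. Hence Lemma~\ref{first} applies with $\tau=T$ and with some $R_0$ such that $R_0^k\le CN$, where $C$ has the dependence stated in the theorem. It gives
\begin{equation}\label{decay}
U_r(T)\le CNr^{-k}\quad\text{for all }r\in2^{\mathbb Z}.
\end{equation}
Since $\int_{A_r}f\dif v\lesssim r^3U_r(T)$ and $k>3$, summation over $r\ge R/2$ proves the theorem.
\end{proof}

\section{Boundedness in the critical case}\label{sectioncrit}
In this section $\gamma=-\frac13$. The coefficients $\kappa_R$ are still bounded by \eqref{kappaJ}, but they need not be small when the energy is large. We show that they can be large only near levels where energy concentrates, and that the number of such levels is bounded.

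\subsection{Zooming in on a level}
For $r\in2^{\mathbb Z}$, $t_0\in[0,T]$ and $x_0\in\R^3$, consider
\begin{equation}\label{zoom}
\tilde f(t,x,v):=f\big(t_0+r^{-\frac83}t,\ x_0+r^{-\frac53}x,\ rv\big),\qquad0\le t\le\tilde T:=r^{\frac83}(T-t_0).
\end{equation}
By \eqref{scaling}, $\tilde f$ satisfies \eqref{class} with the same $\Lambda$ and $E$. We measure the concentration at level $r$ by
\[
\varepsilon_r(\tau):=\Theta_r\big(r^{-\frac53},\tau\big)=\sup_{t_0\le\tau}\sup_{x_0}\iint_{B_1(0)\times A_1}\tilde f(0,x,v)\dif x\dif v .
\]

\begin{lemma}\label{small}
There are universal constants $\varepsilon_0>0$ and $K\in2^{\mathbb N}$, $K\ge2$, with the following property. If $R_0\in2^{\mathbb Z}$ satisfies $R_0^k\ge N$, and $\varepsilon_r(\tau)\le\varepsilon_0$ for all $r>R_0$, then
\[
U_r(\tau)\le2c_0(KR_0/r)^k\quad\text{for all }r,\qquad\varepsilon_r(\tau)\le\tfrac12\varepsilon_0\quad\text{for all }r>KR_0 .
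\]
\end{lemma}

\begin{proof}
A ball of radius $\lambda r^{-5/3}$ can be covered by $C(1+\lambda^3)$ balls of radius $r^{-5/3}$. Combining this with \eqref{trivial}, we find
\[
J_r(\tau)\lesssim\omega\big(\varepsilon_r(\tau)\big),\qquad\omega(\varepsilon):=\int_0^\infty\min\big\{1,\ \varepsilon(1+\lambda^{-3}),\ \lambda^{-3}\big\}^{\frac1q}\dif\lambda .
\]
The function $\omega$ is nondecreasing. Since $q<3$, dominated convergence gives $\omega(\varepsilon)\to0$ as $\varepsilon\to0$. Splitting the sum in \eqref{kappaJ} at $r=R_0$, we obtain
\[
\kappa_R(\tau)\lesssim\omega(\varepsilon_0)+(R_0/R)^\eta\quad\text{for }R>R_0 .
\]
We may thus fix universal $\varepsilon_0>0$ and $K_1\in2^{\mathbb N}$ such that $\kappa_R(\tau)\le\kappa_0$ for all $R>K_1R_0$. Lemma~\ref{first} then gives $U_r(\tau)\le2c_0(K_1R_0/r)^k$. Finally, $\varepsilon_r(\tau)\lesssim U_r(\tau)$ by \eqref{trivial}, so both conclusions hold for a sufficiently large $K\ge K_1$.
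\end{proof}

\subsection{Intermediate value lemma}
The next lemma is the only place where the lower inequality in \eqref{class} is used quantitatively. Particles that start from a bounded set of phase space disperse quickly. The energy available is not enough to make all of them collide, so a fixed proportion keeps its speed.

\begin{lemma}[intermediate value lemma]\label{IVL}
For every $\varepsilon>0$ there is $\delta>0$, depending only on $\varepsilon,\Lambda,E$, such that $\varepsilon_r(T)\ge\varepsilon$ implies
\[
\iint_{\R^3\times A_r}|v|^2f(T,x,v)\dif x\dif v\ge\delta .
\]
\end{lemma}

\begin{proof}
Let $P:=B_1(0)\times A_1$. Choose $(t_0,x_0)$ such that the function \eqref{zoom} satisfies $\iint_P\tilde f(0)\ge\varepsilon/2$, and let $\tilde\rho:=\int\tilde f\dif v$.

\medskip\noindent\textbf{Step 1.} The mean number of future collisions.\\
By \eqref{bath}, we have $L(\tilde f)\le C\tilde\rho^{8/9}$ and $\int\tilde\rho^{5/3}\dif x\le CE$. Hence
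\[
\sup_s\big\|\tilde\rho(s)^{8/9}\big\|_{L^{15/8}}\le CE^{8/15}.
\]
For $(x,v)\in P$, set
\[
D(x,v):=\Lambda\int_0^{\tilde T}L(\tilde f)(s,x+sv,v)\dif s .
\]
The image of the Lebesgue measure on $P$ under $(x,v)\mapsto x+sv$ has the density
\[
n_s(y)=\big|\{v\in A_1:|y-sv|<1\}\big| .
\]
It satisfies $\|n_s\|_{L^1}=|P|$ and $\|n_s\|_{L^\infty}\le C(1+s)^{-3}$. By interpolation, $\|n_s\|_{L^{15/7}}\le C(1+s)^{-8/5}$. H\"older's inequality now gives, with an absolute constant $C_1$,
\[
\iint_PD\dif x\dif v\le C\Lambda\int_0^{\tilde T}\!\!\int\tilde\rho(s,y)^{8/9}n_s(y)\dif y\dif s\le C_1\Lambda E^{8/15}.
\]
This bound does not depend on $\tilde T$.

\medskip\noindent\textbf{Step 2.} Propagation of positivity.\\
Let $D_0:=4C_1\Lambda E^{8/15}/\varepsilon$ and $P_0:=P\cap\{D\le D_0\}$. By Chebyshev's inequality, $|P\setminus P_0|\le\varepsilon/4$. As $\tilde f\le1$, it follows that $\iint_{P_0}\tilde f(0)\ge\varepsilon/4$. The lower inequality in \eqref{class} gives
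\[
\tilde f(\tilde T,x+\tilde Tv,v)\ge e^{-D_0}\tilde f(0,x,v)\quad\text{for almost every }(x,v)\in P_0 .
\]
Since $|v|\ge1$ on $A_1$, and the zoom preserves the energy of the shell,
\[
\iint_{\R^3\times A_r}|v|^2f(T)=\iint_{\R^3\times A_1}|v|^2\tilde f(\tilde T)\ge\frac\varepsilon4e^{-D_0}=:\delta .\qedhere
\]
\end{proof}

\subsection{Counting the levels}
\begin{proof}[Proof of Theorem~\ref{bdd} for $\gamma=-\frac13$]
Let $\varepsilon_0$ and $K$ be given by Lemma~\ref{small}, and let $\delta$ be given by Lemma~\ref{IVL} with $\varepsilon=\varepsilon_0$. Since $\varepsilon_r(0)\lesssim Nr^{-k}$, we can choose $R_0\in2^{\mathbb Z}$ such that $N\le R_0^k\lesssim N$ and $\varepsilon_r(0)\le\varepsilon_0/2$ for all $r>R_0$. For integers $j\ge0$, set
\[
R_j:=K^jR_0,\qquad e_j(\tau):=\sup_{r>R_j}\varepsilon_r(\tau).
\]

\noindent\textbf{Step 1.} Continuity in time.\\
By Lemma~\ref{tame} and \eqref{class}, the function $(\partial_t+v\cdot\nabla_x)f$ is bounded. For fixed $r$ and $\ell$, the integral of $f(t)$ over $B_\ell(x)\times A_r$ is therefore Lipschitz in $t$, uniformly in $x$. Thus each $\varepsilon_r$ is continuous and nondecreasing on $[0,T]$. Moreover,
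\[
\varepsilon_r(T)\lesssim r^{-k}\sup_{t\le T}\|f(t)\|_k\longrightarrow0\quad\text{as }r\to\infty .
\]
It follows that each $e_j$ is continuous.

\medskip\noindent\textbf{Step 2.} No group of levels can be skipped.\\
Suppose that $e_n(T)>\varepsilon_0$ for some $n$, and let $0\le j\le n$. Then $e_j(0)<\varepsilon_0<e_j(T)$, so $e_j(\tau_j)=\varepsilon_0$ for some $\tau_j\in(0,T)$. Lemma~\ref{small}, applied with $R_j$ in place of $R_0$, gives $e_{j+1}(\tau_j)\le\varepsilon_0/2$. Hence there is a dyadic number $r_j\in(R_j,R_{j+1}]$ such that
\[
\varepsilon_{r_j}(T)\ge\varepsilon_{r_j}(\tau_j)=\varepsilon_0 .
\]

\medskip\noindent\textbf{Step 3.} Conclusion.\\
The shells $A_{r_0},\dots,A_{r_n}$ are disjoint. By Lemma~\ref{IVL}, each of them carries energy at least $\delta$ at time $T$, so that $(n+1)\delta\le E$. Consequently $e_n(T)\le\varepsilon_0$ for the universal integer $n:=\lfloor E/\delta\rfloor$. One more application of Lemma~\ref{small} gives
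\[
U_r(T)\le2c_0(R_{n+1}/r)^k\lesssim Nr^{-k}\quad\text{for all }r\in2^{\mathbb Z}.
\]
This is \eqref{decay} with a universal constant, and the theorem follows as before.
\end{proof}

\section{Global regularity}\label{sectionglobal}
Let $X_k$ be the Banach space of functions of $(x,v)$ with finite norm $\|\cdot\|_k$. Let $Y_T$ be the Banach space of measurable functions of $(t,x,v)$ with finite norm $\sup_{t\le T}\|g(t)\|_k$. We write $S_tg(x,v):=g(x-tv,v)$, which is an isometry of $X_k$.

\subsection{Existence, uniqueness and smoothness}
\begin{proof}[Proof of Theorem~\ref{global}]
There is one step for each assertion.

\medskip\noindent\textbf{Step 1.} Global existence.\\
Lemma~\ref{local} provides a solution on a maximal interval $[0,T_*)$ which conserves mass, momentum and energy. Fix $E>\iint|v|^2f_0$. By \eqref{H} and $0\le f\le1$, we have $f\in\mathcal S(T,\Lambda,E)$ for every $T<T_*$.

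Suppose that $T_*<\infty$. Since $k\ge4$, Theorem~\ref{bdd} shows that $\sup_x[f(t,x,\cdot)]$ is bounded on $[0,T_*)$. Lemma~\ref{tame} and \eqref{class} then give
\begin{equation}\label{gronwall}
\|f(t)\|_k\le\|f_0\|_k+C\int_0^t\|f(s)\|_k\dif s\quad\text{for }t<T_*,
\end{equation}
with $C$ independent of $t$. By Gr\"onwall's lemma, $\|f(t)\|_k$ is bounded on $[0,T_*)$. Lemma~\ref{local} extends the solution beyond $T_*$, a contradiction.

\medskip\noindent\textbf{Step 2.} Uniqueness.\\
We adapt the weak-strong argument of Lions \cite{Li2}. Let $g$ be as in (ii) and set $h:=|f-g|$. Using $0\le f,g\le1$, and comparing with $\min\{f,g\}$, we have
\[
f'f'_*(1-f)(1-f_*)-g'g'_*(1-g)(1-g_*)\le f'f'_*(h+h_*)+h'f'_*+f'h'_* .
\]
At points where $g<f$, we also have
\[
gg_*(1-g')(1-g'_*)-ff_*(1-f')(1-f'_*)\le fh_*+ff_*(h'+h'_*).
\]
The right-hand sides are linear in $h$, and their coefficients involve only $f$. The measure $|v-v_*|^\gamma\dif\sigma\dif v_*\dif v$ is invariant under exchanging the two particles and under exchanging pre- and post-collisional velocities. Integration along characteristics and Lemma~\ref{tame} therefore give, for $t\le T$,
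\[
\iint(f-g)^+(t)\le\Lambda\int_0^t\!\!\iint h\,\big(4G(f,f)+3L(f)\big)\le C_T\int_0^t\!\!\iint h .
\]
Since $\iint g(t)\le\iint f(t)$, we have $\iint h\le2\iint(f-g)^+$. Gr\"onwall's lemma yields $h=0$.

\medskip\noindent\textbf{Step 3.} Smoothness.\\
Let $f_0$ be a Schwartz function, and fix $T>0$ and any $k\ge4$. By Steps 1 and 2, $f\in Y_T$. The quartic terms in \eqref{Q} cancel. By Lemma~\ref{tame}, $Q$ is thus the sum of a bounded quadratic map and a bounded cubic map on $X_k$. Hence
\[
\Phi(g_0,g)(t):=g(t)-S_tg_0-\int_0^tS_{t-s}Q(g(s))\dif s
\]
defines a smooth map from $X_k\times Y_T$ to $Y_T$. The derivative $\partial_g\Phi(f_0,f)$ is the identity minus a Volterra operator whose $n$th power has norm at most $(CT)^n/n!$, so it is invertible. By the implicit function theorem, the solution $g\in Y_T$ of $\Phi(g_0,g)=0$ depends smoothly on $g_0\in X_k$ near $f_0$. Solutions in $Y_T$ are unique by Gr\"onwall's lemma.

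By Galilean invariance, the solution with datum $f_0(x+y,v+w)$ is $f(t,x+y+tw,v+w)$. This datum is a smooth $X_k$-valued function of $(y,w)\in\R^6$. Differentiating at $(y,w)=0$ shows that $\nabla_x^i(t\nabla_x+\nabla_v)^jf\in Y_T$ for all $i,j$. Thus all derivatives of $f$ in $(x,v)$ belong to $Y_T$. As $k$ is arbitrary, the equation gives the same for derivatives involving $t$.
\end{proof}

\subsection{Scattering}
For $\gamma>-1$, Theorem~\ref{bdd} bounds the density uniformly in time. We combine this with the decay given by the conservation of $\iint|x-tv|^2f$, as in \cite{Pe}.

\begin{corollary}\label{scatter}
In Theorem~\ref{global}, assume also that $\gamma>-1$ and $\iint|x|^2f_0<\infty$. Then there is $f_\infty\in L^1(\R^6)$ such that
\[
\|f(t)-S_tf_\infty\|_{L^1(\R^6)}\le\frac{C}{1+t}\quad\text{for all }t\ge0,
\]
where $C$ depends on $\gamma$, $\Lambda$ and $f_0$.
\end{corollary}

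\begin{proof}
By Lemma~\ref{local}, both $\iint|v|^2f$ and $\iint|x-tv|^2f$ are conserved. The second inequality in \eqref{bath}, centered at $0$ and at $x/t$, gives $\int\rho^{5/3}\dif x\le C(1+t)^{-2}$. By Theorem~\ref{bdd}, $\rho$ is bounded on $[0,\infty)\times\R^3$. Since $2+\frac\gamma3>\frac53$, it follows from \eqref{bath} that
\[
\|Q(f)(t)\|_{L^1}\le2\Lambda\iint fL(f)\le C\int\rho^{2+\frac\gamma3}\dif x\le C(1+t)^{-2}.
\]
It suffices to take $f_\infty:=f_0+\int_0^\infty S_{-s}Q(f)(s)\dif s$.
\end{proof}

\subsection{Classical particles and bosons}
For $\varsigma\in\{-1,0,1\}$, let $Q_\varsigma$ be the operator \eqref{Q} with every factor $1-f$ replaced by $1+\varsigma f$. The values $\varsigma=0$ and $\varsigma=1$ describe classical particles and bosons. Mild solutions are then defined without the constraint $f\le1$.

\begin{corollary}\label{classical}
Assume \eqref{H}, $\varsigma\in\{0,1\}$ and $k\ge4$. Let $0\le f_0\in X_k$ have finite mass and energy, and let $[0,T_*)$ be the maximal interval of existence of the solution given by Lemma~\ref{local}. If $T_*<\infty$, then
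\[
\limsup_{t\to T_*}\|f(t)\|_{L^\infty(\R^6)}=\infty .
\]
\end{corollary}

\begin{proof}
Suppose that $f\le m$ on $[0,T_*)$ for some $m\ge1$, and fix $E>\iint|v|^2f_0$. Then $f/m$ belongs to $\mathcal S(T,\Lambda m(1+m)^2,E)$ for every $T<T_*$. Theorem~\ref{bdd} and Lemma~\ref{tame} give \eqref{gronwall}, so the solution extends beyond $T_*$.
\end{proof}

\subsection{The two-dimensional Fermi gas}
In two dimensions, a contact interaction with constant scattering amplitude leads to a constant kernel $B$. This kernel is not integrable either.

\begin{theorem}\label{twoD}
Consider \eqref{BFD} with $x,v\in\R^2$, $\sigma\in\mathbb S^1$ and $0\le B\le\Lambda$. Then all conclusions of Theorem~\ref{global} hold for $k\ge4$ and $f_0$ satisfying \eqref{data}.
\end{theorem}

\begin{proof}
Define $G$ with $\gamma=0$, and let $L(h):=2\pi\int h$. Carleman's representation becomes $G(g,h)(v)=2\int g(v+a)h(v+b)\dif\m$, where $a^\perp$ and $b^\perp$ are now lines.

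\medskip\noindent\textbf{Step 1.} The pointwise estimate.\\
Replace $1+s$ by $(1+s)^2$ in the definition of $[h]$, so that again $[h]\le C\|h\|_4$. In the plane, the first inequality in \eqref{bath} reads
\[
\int h(u)|u-v|^{-1}\dif u\le C\|h\|_{L^\infty}^{1/2}\|h\|_{L^1}^{1/2}.
\]
Integrating first over $a\in b^\perp$, and splitting at $|u|=|v|/2$ as in Lemma~\ref{tame}, we get for $g,h\ge0$
\[
G\big(g\one_{|\cdot|\ge|v|/2},h\big)(v)\le C\|g\|_k\langle v\rangle^{1-k}\int\frac{h(u)}{|u-v|}\dif u\le C\|g\|_k\,[h]\,\langle v\rangle^{-k}.
\]
Thus Lemma~\ref{tame} holds in the plane. So do Lemma~\ref{local} and Steps 2 and 3 of the proof of Theorem~\ref{global}, since they use no other estimate. It remains to prove global existence.

\medskip\noindent\textbf{Step 2.} The averaging estimate.\\
Let $f\in Y_T$ be a solution with energy at most $E$. Define $\theta_r$ and $U_r=U_r(T)$ as before, with $q=3$ and with the normalization $r^{-2}$ instead of $r^{-3}$. Let $v\in A_R$, let $S=2^jR$ with $j\ge-1$, and set $M:=\max\{r,R\}$. If $v+a\in A_S$, then $|a|\le6S$. H\"older's inequality with the weight $|a|^{1/3}$ gives
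\begin{align*}
G(f\one_{A_S},f\one_{A_r})(v)
&\le C\Big(r\int_{A_S}f^3\Big)^{\frac13}\Big(S^{\frac12}\int_{A_r}\frac{f(u)}{|u-v|}\dif u\Big)^{\frac23}\\
&\le C\,S\,U_S\,r^{\frac53}M^{-\frac23}\theta_r^{\frac13}.
\end{align*}
In the second line we used $\int_{A_r}f(u)|u-v|^{-1}\dif u\le Cr^2M^{-1}\theta_r^{1/2}$, which follows from the same two cases as in Lemma~\ref{gain}. The energy bound gives
\[
R^{-2}\int_{A_R}\theta_r(t-s,x-sv)\dif v\le E\,r^{-4}(Rs)^{-2}.
\]
Arguing as in Lemma~\ref{VA}, and noting that $\sum_r(rR)^{1/3}M^{-2/3}\le C$, we arrive at
\[
U_R\le C\|f_0\|_kR^{-k}+C\Lambda(ET)^{\frac13}\sum_{j\ge-1}2^jU_{2^jR}.
\]

\medskip\noindent\textbf{Step 3.} Conclusion.\\
There is $T_0>0$, depending only on $k,\Lambda,E$, such that for $T\le T_0$ the last term can be absorbed in $\sup_RR^kU_R$. This gives $U_R\le C\|f_0\|_kR^{-k}$, hence $[f(t,x,\cdot)]\le C(1+\|f_0\|_k)$, and then \eqref{gronwall}. The solution therefore exists on $[0,T_0]$. As the energy is conserved, the argument can be repeated with the same $T_0$ indefinitely.
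\end{proof}

\appendix
\section{Local existence}
The following construction is standard. The truncation is the one used by Dolbeault \cite{Do}.

\begin{lemma}\label{local}
Assume \eqref{H}, $k\ge4$ and $\varsigma\in\{-1,0,1\}$. Let $0\le f_0\in X_k$ have finite mass and energy, with $f_0\le1$ if $\varsigma=-1$. Then there is $T>0$, depending only on $\gamma,\Lambda,k$ and an upper bound for $\|f_0\|_k$, such that $(\partial_t+v\cdot\nabla_x)f=Q_\varsigma(f)$ has a unique mild solution in $Y_T$ with datum $f_0$. It satisfies $f\ge0$, and $f\le1$ if $\varsigma=-1$. It conserves mass, momentum and energy, and also $\iint|x-tv|^2f$ if this quantity is finite initially.
\end{lemma}

\begin{proof}
Let $\bar f:=\min\{f^+,1\}$ if $\varsigma=-1$, and $\bar f:=f^+$ otherwise. By Lemma~\ref{tame}, the maps $f\mapsto Q_\varsigma(f)$ and $f\mapsto Q_\varsigma(\bar f)$ are Lipschitz on bounded subsets of $X_k$. Hence, for $T$ as in the statement, the iterates
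\[
f^{(0)}:=0,\qquad f^{(n+1)}(t):=S_tf_0+\int_0^tS_{t-s}Q_\varsigma\big(\overline{f^{(n)}}(s)\big)\dif s
\]
converge in $Y_T$ to a fixed point $f$. We have $Q_\varsigma(\bar f)\ge0$ wherever $f\le0$. If $\varsigma=-1$, we also have $Q_\varsigma(\bar f)\le0$ wherever $f\ge1$. Following characteristics, we deduce that $f=\bar f$. Uniqueness in $Y_T$ follows from Gr\"onwall's lemma.

Let $\varphi$ be one of the functions $1$, $|v|^2$ and $|x-tv|^2$. It is nonnegative and constant along characteristics, and it satisfies $\varphi+\varphi_*=\varphi'+\varphi'_*$. Thus $\int\varphi\,G(h,h)\dif v=\int\varphi\,hL(h)\dif v$ for $h\ge0$. Since the iterates are bounded in $Y_T$,
\[
\iint\varphi\,|f^{(n+1)}(t)|\le\iint\varphi|_{t=0}\,f_0+C\int_0^t\!\!\iint\varphi\,|f^{(n)}| .
\]
If the initial integral is finite, induction and Fatou's lemma show that $\iint\varphi f(t)$ is bounded on $[0,T]$. The gain and loss terms are then integrable against $\varphi$, and the symmetries of the collision measure give $\int\varphi\,Q_\varsigma(f)\dif v=0$. The same holds for $\varphi=v$, because $|v|\le1+|v|^2$. This proves the conservation laws.
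\end{proof}

\begin{thebibliography}{99}
\bibitem{ACG} R.~Alonso, E.~Carneiro and I.~M. Gamba, Convolution inequalities for the Boltzmann collision operator, \emph{Comm. Math. Phys.} 298 (2010), 293--322.
\bibitem{BD} C.~Bardos and P.~Degond, Global existence for the Vlasov-Poisson equation in 3 space variables with small initial data, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 2 (1985), 101--118.
\bibitem{BCP} A.~Biryuk, W.~Craig and V.~Panferov, Strong solutions of the Boltzmann equation in one spatial dimension, \emph{C. R. Math. Acad. Sci. Paris} 342 (2006), 843--848.
\bibitem{Bo} J.~Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, \emph{J. Amer. Math. Soc.} 12 (1999), 145--171.
\bibitem{Ca} T.~Carleman, \emph{Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz}, Almqvist \& Wiksells, Uppsala, 1957.
\bibitem{CP} F.~Castella and B.~Perthame, Estimations de Strichartz pour les \'equations de transport cin\'etique, \emph{C. R. Acad. Sci. Paris S\'er. I} 322 (1996), 535--540.
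\bibitem{DPL} R.~J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989), 321--366.
\bibitem{Do} J.~Dolbeault, Kinetic models and quantum effects: a modified Boltzmann equation for Fermi-Dirac particles, \emph{Arch. Rational Mech. Anal.} 127 (1994), 101--131.
\bibitem{GH} W.~Golding and C.~Henderson, Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation, arXiv:2608.31071.
\bibitem{GIMV} F.~Golse, C.~Imbert, C.~Mouhot and A.~Vasseur, Harnack inequality for kinetic Fokker-Planck equations with rough coefficients and application to the Landau equation, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 19 (2019), 253--295.
\bibitem{HJKLP} L.~He, J.-C. Jiang, J.-I. Kim, D.~Lee and S.~Park, A kinetic concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.
\bibitem{JSWZZ} N.~Jiang, F.~Shao, D.~Wei, Z.~Zhang and K.~Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.
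\bibitem{ZLi} Z.~Li, Existence and uniqueness of solutions to the Fermi-Dirac Boltzmann equation for soft potentials, \emph{Quart. Appl. Math.} 82 (2024).
\bibitem{Li2} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications II, \emph{J. Math. Kyoto Univ.} 34 (1994), 429--461.
\bibitem{Li3} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications III, \emph{J. Math. Kyoto Univ.} 34 (1994), 539--584.
\bibitem{LP} P.-L. Lions and B.~Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system, \emph{Invent. Math.} 105 (1991), 415--430.
\bibitem{Lu} X.~Lu, On the Boltzmann equation for Fermi-Dirac particles with very soft potentials: global existence of weak solutions, \emph{J. Differential Equations} 245 (2008), 1705--1761.
\bibitem{No} L.~W. Nordheim, On the kinetic method in the new statistics and its application in the electron theory of conductivity, \emph{Proc. Roy. Soc. London A} 119 (1928), 689--698.
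\bibitem{OW} Z.~Ouyang and L.~Wu, On the quantum Boltzmann equation near Maxwellian and vacuum, \emph{J. Differential Equations} 316 (2022), 471--551.
\bibitem{Pe} B.~Perthame, Time decay, propagation of low moments and dispersive effects for kinetic equations, \emph{Comm. Partial Differential Equations} 21 (1996), 659--686.
\bibitem{Si} L.~Silvestre, Oscillation properties of scalar conservation laws, \emph{Comm. Pure Appl. Math.} 72 (2019), 1321--1348.
\bibitem{UU} E.~A. Uehling and G.~E. Uhlenbeck, Transport phenomena in Einstein-Bose and Fermi-Dirac gases I, \emph{Phys. Rev.} 43 (1933), 552--561.
\bibitem{Vi} C.~Villani, A review of mathematical topics in collisional kinetic theory, in \emph{Handbook of Mathematical Fluid Dynamics, Vol.~I}, North-Holland, 2002, 71--305.
\bibitem{Wy} D.~Wynter, Global well-posedness and large data estimates for the 1D Boltzmann equation, arXiv:2305.07626.
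\bibitem{Zhu} Y.~Zhu, Velocity averaging and H\"older regularity for kinetic Fokker-Planck equations with general transport operators and rough coefficients, arXiv:2010.03867.
\bibitem{Zhu26} Y.~Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.
\end{thebibliography}

\end{document}
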